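\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Finitely Presented Diagram Groups are of Type $F_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\sh}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}

\begin{document}
\maketitle

\begin{abstract}
A diagram group is the fundamental group of a space of execution paths of a
$2$-dimensional globular CW-complex. Thompson's group $F$ is the best known
example. By a theorem of Farley, the diagram groups of a finite complex are of
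type $F_\infty$ when its paths fall into finitely many homotopy classes. This is
a hypothesis on the complex, and it leaves open which finiteness properties a
diagram group can have in general.

We prove that a diagram group which is finitely presented, or merely of type
$FP_2$ over some nonzero commutative ring, is of type $F_\infty$. Its Dehn
function is $O(n^2(\log n)^{2+\varepsilon})$. Moreover it either contains $F$ or
has a finite classifying space.

The method is to attach globes which erase the intermediate states of a path,
and then to keep only the paths whose subpaths lie in a given finite set of
homotopy classes. Because a subpath has only two ends, this truncation preserves
nonpositive curvature.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a producer $a$ and a consumer $b$ communicating through a queue. A
configuration is a word $ax\cdots xb$, with one letter $x$ for each waiting item.
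The producer may replace $a$ by $ax$, the consumer may replace $xb$ by $b$, and
an item may be processed on the spot, which replaces $x$ by $x$. Suppose that
every action can be undone, and that actions on disjoint parts of the word can be
performed simultaneously. Then $k$ simultaneous actions span a $k$-cube, and the
fundamental group of the resulting cube complex is the wreath product $\Z\wr\Z$.
This group is finitely generated but not finitely presented: the actions on two
items commute, and each distance between the two items requires a new relation.
Here finiteness fails on \emph{pairs} of actions. The subject of this paper is
whether another system of this kind can behave well on pairs and badly on
triples.

These systems have a natural description in directed topology. Gaucher and
Goubault \cite{GG} build directed spaces, the \emph{globular CW-complexes}, out of
globes $Glob(Z)$, and study them through their spaces of execution paths. The
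basic fact is that the path space of $Glob(Z)$ is homotopy equivalent to $Z$. In
dimension $2$, the edges are letters, the $2$-cells are rewriting rules, and the
path space is modelled by a cube complex as above, which goes back to Squier
\cite{SOK}. Its fundamental groups are the \emph{diagram groups}, whose theory was
developed by Guba and Sapir \cite{GS97,GS99}. Their interpretation by spaces of
directed paths is in \cite{GS06}, and \cite{Gen22} is a survey. The class contains
Thompson's group $F$, the group $\Z\wr\Z$ and many right-angled Artin groups.

A group is of type $F_n$ if it has a classifying space with finite $n$-skeleton,
and of type $F_\infty$ if this holds for all $n$. It is of type $FP_n$ over a ring
$\Lambda$ if the trivial module $\Lambda$ has a projective resolution which is
finitely generated up to degree $n$. Type $F_2$ means finitely presented, and it
implies $FP_2$. In general these conditions are all different, already for
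subgroups of right-angled Artin groups \cite{Sta,BB}. The group $F$ itself has
subgroups of type $F_n$ and not of type $F_{n+1}$ for every $n$ \cite{BGK}.

Brown and Geoghegan proved that $F$ is of type $F_\infty$ \cite{BG}. The closest
earlier result to ours is due to Farley \cite{Far}. He showed that Squier's
complexes are nonpositively curved, and that the diagram groups of a finite
presentation of a \emph{finite} semigroup are of type $F_\infty$. Another proof of
the latter statement is in \cite{GS06}. As for isoperimetry, Guba proved that the
Dehn function of $F$ is quadratic \cite{Gu}. To our knowledge it has remained open
whether a diagram group can be of type $F_n$ and not of type $F_{n+1}$ for some
$n\geq 2$, and whether every finitely presented diagram group has a polynomial
Dehn function. We answer both questions, with no hypothesis on the complex or on
the semigroup.

Section~\ref{s-complex} fixes the vocabulary. Section~\ref{s-short} contains the
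main construction. In \cite{GG}, a deformation is \emph{spatial} if it moves paths
across globes, and \emph{temporal} if it inserts or forgets an intermediate state.
We attach globes which perform the temporal deformations spatially, and we
truncate the new path space in a way which, for the queue, amounts to bounding its
capacity. The truncations are nonpositively curved (Theorem~\ref{npc}), and a
diagram group of type $FP_2$ is a retract of the fundamental group of one of them
(Theorem~\ref{retract}).

Next, Section~\ref{s-finite} proves the main result: \emph{for a diagram group,
type $FP_2$ over any nonzero commutative ring, finite presentability and type
$F_\infty$ are equivalent} (Theorem~\ref{main}). It also shows that such a group
has a finite classifying space unless it contains $F$ (Theorem~\ref{alt}).

Then Section~\ref{s-dehn} bounds the Dehn function of every finitely presented
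diagram group by $n^2(\log n)^{2+\varepsilon}$ (Theorem~\ref{dehn}). The proof
uses the time coordinate of the globes to give a date to each intermediate state,
and erases the dates in a random order.

Section~\ref{s-why} explains, with the globe functor, why none of this survives
in dimension $3$.

\section{Two-dimensional globular CW-complexes}\label{s-complex}

This section recalls the objects under study. Its content is known.

\subsection{Nonpositively curved cube complex}

Our cube complexes may be infinite dimensional, and faces of a cube may be
identified. A cube complex is \emph{nonpositively curved} if the link of each
vertex is a flag simplicial complex. We use three standard facts, for which we
refer to \cite{Sag,Che,HW} and, in infinite dimension, to the appendices of
\cite{Lea}.
\begin{itemize}
\item[(C1)] The universal cover of a connected nonpositively curved cube complex
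is CAT(0). In particular it is contractible, and its $1$-skeleton is a median
graph.
\item[(C2)] In a CAT(0) cube complex, two distinct edges at a vertex are dual to
distinct hyperplanes, and they span a square if these hyperplanes cross. Two
squares dual to the same pair of hyperplanes are joined by a sequence of squares
in which consecutive terms are opposite faces of a $3$-cube.
\item[(C3)] A cubical map between nonpositively curved cube complexes which embeds
each link as a full subcomplex is injective on fundamental groups.
\end{itemize}

\subsection{Path space: definition and examples}

The globe $Glob(Z)$ is obtained from $Z\times[0,1]$ by collapsing each end to a
point, and time runs along the second coordinate. A $2$-dimensional globular
CW-complex $K$ has states, edges $Glob(D^0)$ and $2$-cells $Glob(D^1)$. The
attaching maps are non-contracting, so the boundary of a $2$-cell $r$ consists of
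two \emph{nonempty} directed edge paths $r^-$ and $r^+$ with the same extremities.
We write $r:r^-\Rightarrow r^+$. These are the data of a directed $2$-complex in
the sense of \cite{GS06}.

Replacing $r^-$ by $r^+$ in a path, or conversely, gives a path. So the groups
defined below do not change if all states are identified, and from now on a
\emph{complex} is a $2$-dimensional globular CW-complex with one state. Its paths
are the words in the set of edges.

An execution path crossing a $2$-cell has one transverse parameter, in $D^1$. This
leads to the following model, which is the only one used in the proofs.

\begin{defn}
The \emph{path space} $\P K$, or Squier complex, is the cube complex with one
$k$-cube for each nonempty expression $u_0r_1u_1\cdots r_ku_k$, where the $r_i$
are $2$-cells and the $u_i$ are possibly empty words. The faces are obtained by
replacing some $r_i$ by $r_i^-$ or $r_i^+$. The \emph{diagram group} of $K$ at a
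nonempty word $w$ is $D(K,w)=\pi_1(\P K,w)$.
\end{defn}

Concatenation makes $M=\pi_0(\P K)$ a semigroup. The image of a word $u$ in $M$ is
its \emph{class} $[u]$. A word $v$ of length $|v|$ has \emph{cuts} $0,1,\dots,|v|$,
and those other than $0$ and $|v|$ are \emph{interior}. A \emph{factor} of $v$ is
the subword between two distinct cuts, called its \emph{ends}.

A \emph{move} at $v$ is an oriented edge of $\P K$ starting at $v$. It is given by
a $2$-cell $r$, a sign $\epsilon$ and a decomposition $v=ar^\epsilon b$, and it
leads to $ar^{-\epsilon}b$. The displayed occurrence of $r^\epsilon$ is the
\emph{block} of the move. Since blocks are nonempty, the corners of cubes at $v$
correspond bijectively to the sets of moves whose blocks are pairwise disjoint,
that is, without common letter. Hence the links are flag simplicial complexes and
$\P K$ is nonpositively curved \cite{Far}.

\begin{ex}\label{dunce}
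Let $K_F$ have one edge $x$ and one $2$-cell $x\Rightarrow xx$. Then $\P K_F$ is
connected and its fundamental group is $F$ \cite{GS97}.
\end{ex}

\begin{ex}\label{queue}
The queue has edges $a,x,b$ and $2$-cells $a\Rightarrow ax$, $xb\Rightarrow b$ and
$x\Rightarrow x$. Its diagram group at $ab$ is $\Z\wr\Z$ \cite{GS99}.
\end{ex}

\begin{prop}\label{fg}
A finitely generated diagram group is a diagram group of a finite complex.
\end{prop}

\begin{proof}
Finitely many loops generating $D(K,w)$ lie in $\P K_0$ for some finite subcomplex
$K_0$ containing $w$. The map $D(K_0,w)\to D(K,w)$ is then onto, and it is
injective by (C3).
\end{proof}

\subsection{Substitution and transport of time}\label{s-transport}

\begin{lem}\label{subst}
Let $K$ and $L$ be complexes. Choose a nonempty word $\phi(e)$ of $L$ for each edge
$e$ of $K$, and extend $\phi$ to words. Choose an edge path $\phi(r)$ of $\P L$
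from $\phi(r^-)$ to $\phi(r^+)$ for each $2$-cell $r$ of $K$. Then
$arb\mapsto\phi(a)\phi(r)\phi(b)$ induces homomorphisms $D(K,w)\to D(L,\phi(w))$.
\end{lem}

\begin{proof}
The image of the boundary of a square $arbr'c$ is filled by the map
$(t,t')\mapsto\phi(a)\,\phi(r)(t)\,\phi(b)\,\phi(r')(t')\,\phi(c)$.
\end{proof}

If the two sides of a globe are run through at constant speed, its time coordinate
identifies them affinely. Accordingly, the \emph{transport} along the move
$ar^\epsilon b\to ar^{-\epsilon}b$ is the increasing homeomorphism
\[[0,|ar^\epsilon b|]\longrightarrow[0,|ar^{-\epsilon}b|]\]
which is affine on the block and is a translation on each side of it. Opposite
moves have inverse transports, and the two ways around a square give the same map.
So every edge path of $\P K$ has a transport, which depends only on its homotopy
class with fixed extremities.

\section{Shortcuts and truncations}\label{s-short}

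In this section $K$ is a finite complex and $w$ is a nonempty word. The semigroup
$M$ may be infinite.

\subsection{Attaching the shortcuts}

\begin{defn}
The complex $\hK$ has the edges of $K$ and one more edge $\sh{s}$, called a
\emph{shortcut}, for each $s\in M$. Its $2$-cells are:
\begin{itemize}
\item[(a)] a cell $e\Rightarrow\sh{[e]}$ for each edge $e$ of $K$;
\item[(b)] a cell $\sh{s}\sh{t}\Rightarrow\sh{st}$ for all $s,t\in M$;
\item[(c)] two cells $r':r^-\Rightarrow\sh{s}$ and $r'':r^+\Rightarrow\sh{s}$ for
each $2$-cell $r$ of $K$, where $s=[r^-]=[r^+]$.
\end{itemize}
\end{defn}

Crossing a globe of type (b) forgets an intermediate state. We say that it
\emph{erases} the corresponding cut. The class of a word of $\hK$ is defined by
giving $\sh{s}$ the class $s$. Moves preserve the class.

Give the edges of $K$ height $2$ and the shortcuts height $1$, and let the height
of a word be the sum of the heights of its letters. A move from the left side of a
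cell of $\hK$ to its right side lowers the height, and is called \emph{descending}.
Each cube of $\P\hK$ has a \emph{top} vertex, from which the others are reached by
descending moves. We denote by $\ell$ the greatest length of the left side of a
cell of $\hK$.

The next statement is a variant of the completion argument of \cite{GS06}.

\begin{prop}\label{hat}
The group $D(K,w)$ is a retract of $D(\hK,w)$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{subst} twice, each time with the identity on the edges of $K$.
From $K$ to $\hK$, let $\iota(r)$ be $r'$ followed by the inverse of $r''$. From
$\hK$ to $K$, let $\rho(\sh{s})$ be any word of $K$ of class $s$. The two sides of
each cell of $\hK$ are sent to words of the same class, so we may choose
connecting paths for the cells of types (a) and (b) and for the cells $r''$. Let
$\rho(r')$ be $r$ followed by $\rho(r'')$. Then $\rho\iota$ sends each edge of
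$\P K$ to a path homotopic to that edge.
\end{proof}

\subsection{The truncated path space}

The letter $S$ always denotes a finite subset of $M$ which contains the classes of
all factors of $w$.

\begin{defn}
A word of $\hK$ is \emph{admissible} if its class is $[w]$ and the class of each of
its factors belongs to $S$. The \emph{truncated path space} $Y_S\subset\P\hK$
consists of the cubes all of whose vertices are admissible. We set
$G_S=\pi_1(Y_S,w)$.
\end{defn}

\begin{ex}
In Example~\ref{queue}, take $S=\{[a],[b],[ab],[x],\dots,[x^N]\}$. The word $ax^kb$
is admissible if and only if $k\leq N$. In Example~\ref{dunce} the semigroup has
one element, and words of all lengths are admissible.
\end{ex}

\begin{lem}\label{basic}
A descending move takes an admissible word to an admissible word. Moreover:
\begin{enumerate}
\item a cube belongs to $Y_S$ if and only if its top vertex is admissible;
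\item $Y_S$ is connected and locally finite, and it has finitely many cubes below
any given height;
\item $D(\hK,w)$ is the direct limit of the groups $G_S$.
\end{enumerate}
\end{lem}

\begin{proof}
A descending move replaces its block by a single letter. So each factor of the new
word has the class of a factor of the old one. This gives the first assertion and
(1). Every word of class $[w]$ descends to $\sh{[w]}$ by moves of types (a) and
(b), so $Y_S$ is connected. Admissible words use finitely many letters, a word has
finitely many descending moves, and a move changes the height by at most $2\ell$.
This gives (2). Finally every finite subcomplex of the component of $w$ in $\P\hK$
lies in some $Y_S$, which gives (3).
\end{proof}

The subcomplex $Y_S$ is in general not locally convex in $\P\hK$: it may contain
three corners of a square and not the fourth. Nevertheless:

\begin{thm}\label{npc}
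The cube complex $Y_S$ is nonpositively curved.
\end{thm}

\begin{proof}
Let $v$ be an admissible word, and let $J$ be a set of pairwise adjacent vertices
of its link in $Y_S$. These are moves with pairwise disjoint blocks. For
$I\subset J$, let $v_I$ be the word obtained by performing the moves of $I$. By
hypothesis $v_I$ is admissible when $I$ has at most two elements. We must show
that it is admissible for every $I$.

Let $u$ be a factor of $v_I$. The word $v_I$ contains one rewritten block for each
element of $I$. Let $I_0\subset I$ be the set of moves whose rewritten block has an
end of $u$ strictly inside it. Since $u$ has two ends, $I_0$ has at most two
elements. Every other rewritten block is contained in $u$ or disjoint from $u$.
Undoing the moves of $I\setminus I_0$ therefore turns $u$ into a factor of
$v_{I_0}$ of the same class. Hence $[u]\in S$.
\end{proof}

\subsection{Comparison with the full path space}

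The following proof checks the specialness conditions of Haglund and Wise
\cite{HW} on a covering of $Y_S$. For Squier complexes themselves, specialness was
studied by Genevois \cite{Gen18}.

\begin{prop}\label{kernel}
The kernel $N_S$ of $G_S\to D(\hK,w)$ embeds in a right-angled Artin group.
Consequently every nontrivial subgroup of $N_S$ maps onto $\Z$.
\end{prop}

\begin{proof}
Let $X$ be the universal cover of the component of $w$ in $\P\hK$. Let $Z\subset X$
be the component of the preimage of $Y_S$ which contains the base point. Then
$\pi_1Z=N_S$, and $Z$ is nonpositively curved by Theorem~\ref{npc}. Let $\Gamma$ be
the graph whose vertices are the hyperplanes of $X$, two of them being adjacent if
some square \emph{of $Z$} is dual to both. Orient all edges in the descending
direction. Sending each edge to its hyperplane defines a cubical map from $Z$ to
the Salvetti complex of the right-angled Artin group $A_\Gamma$. By (C2) this map
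is injective on each link. As the links are flag, (C3) applies once we have shown
the following: two edges of $Z$ at a vertex $z$ which are dual to adjacent
hyperplanes span a square of $Z$.

By (C2) they span a square $Q$ of $X$. Let $Q'$ be a square of $Z$ dual to the same
hyperplanes. Passing from a square $ar_1br_2c$ to the opposite face of a $3$-cube
changes one of $a,b,c$ by a move. So by (C2) the squares $Q$ and $Q'$ lie over
\[ar_1br_2c\qquad\hbox{and}\qquad a'r_1b'r_2c',\]
where $b$ and $b'$ are both empty or have the same class. Let $u$ be a factor of a
vertex of $Q$. There are two cases.
\begin{itemize}
\item Each of the two blocks has an end of $u$ strictly inside it. Then $u=pbq$,
where $p$ is a suffix of a side of $r_1$ and $q$ is a prefix of a side of $r_2$.
The word $pb'q$ has the same class and is a factor of a vertex of $Q'$.
\item One of the blocks is contained in $u$ or disjoint from $u$. Put this block in
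the state which it has at $z$. This turns $u$ into a factor, of the same class, of
$z$ or of one of its two neighbours in $Q$. These three vertices are in $Z$.
\end{itemize}
In both cases $[u]\in S$. Hence $Q\subset Z$, and $N_S$ embeds in $A_\Gamma$.

A nontrivial element of $A_\Gamma$ survives in a finitely generated right-angled
Artin retract, and then in a finitely generated torsion-free nilpotent quotient
\cite{DK}. Every nontrivial subgroup of such a nilpotent group maps onto $\Z$.
\end{proof}

\begin{thm}\label{retract}
Suppose that $G=D(K,w)$ is of type $FP_2$ over a nonzero commutative ring
$\Lambda$. Then $G$ is a retract of $G_S$ for some $S$.
\end{thm}

\begin{proof}
The group $G$ is finitely generated. Write $G=\Phi/N$ with $\Phi$ free of finite
rank. By hypothesis the relation module $N^{ab}\otimes\Lambda$ is finitely
generated over $\Lambda G$. Choose finitely many elements of $N$ which generate
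it, and let $H$ be the quotient of $\Phi$ by their normal closure. Then $H$ is
finitely presented, and the kernel $P$ of $H\to G$ satisfies
$P^{ab}\otimes\Lambda=0$. In particular $P$ does not map onto $\Z$.

By Lemma~\ref{basic}(3), the composite $H\to G\stackrel{\iota}{\to}D(\hK,w)$ lifts
to a homomorphism $\theta:H\to G_S$ for some $S$. We have $\theta(P)\subset N_S$,
so $\theta(P)$ is trivial by Proposition~\ref{kernel}. Thus $\theta$ factors
through $G$, and by Proposition~\ref{hat} the composite
$G\to G_S\to D(\hK,w)\stackrel{\rho}{\to}G$ is the identity.
\end{proof}

\section{Finiteness properties}\label{s-finite}

\subsection{Descending links}

We now show that every $G_S$ is of type $F_\infty$. The argument is the Morse
theory of \cite{Bro,BB}, applied as in \cite{Far}. It relies on a well-known
property of families of intervals. By convention every space is $(-2)$-connected,
and $(-1)$-connected means nonempty.

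\begin{lem}\label{intervals}
Consider a finite family of nonempty finite intervals of integers, with repetitions
allowed. Let $L$ be the simplicial complex of its pairwise disjoint subfamilies. If
every maximal simplex of $L$ has at least $k$ vertices, then $L$ is
$(k-2)$-connected.
\end{lem}

\begin{proof}
The case $k=0$ is trivial, so let $k\geq1$. Let $I_0$ be a member with least right
extremity, and let $I_1,\dots,I_m$ be the other members which meet it. They all
contain this extremity, so a simplex contains at most one of $I_0,\dots,I_m$.
Hence $L$ is obtained from the star of $I_0$, which is contractible, by attaching
a cone on the link $L_j$ of each $I_j$ with $j\geq1$. So $L$ is homotopy equivalent
to the wedge of the suspensions of the $L_j$. Each $L_j$ is a complex of the same
kind whose maximal simplices have at least $k-1$ vertices, and we conclude by
induction.
\end{proof}

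\begin{thm}\label{GSfinite}
For every finite complex $K$ and all $w$ and $S$, the group $G_S$ is of type
$F_\infty$.
\end{thm}

\begin{proof}
The universal cover $\tY_S$ is contractible by Theorem~\ref{npc}. The height extends
affinely to its cubes and is nonconstant on each edge. Let $\tY_S^{\leq t}$ be the
union of the cubes whose top vertex has height at most $t$. The group $G_S$ acts on
it freely, and cocompactly by Lemma~\ref{basic}(2). Up to homotopy,
$\tY_S^{\leq t+1}$ is obtained from $\tY_S^{\leq t}$ by coning off the descending
links of the vertices of height $t+1$ \cite{BB}.

By Lemma~\ref{basic}(1), the descending link at an admissible word $v$ is the
complex of all sets of descending moves with pairwise disjoint blocks. Any two
consecutive letters contain the block of a descending move of type (a) or (b). So
a maximal set of $k$ moves leaves no two consecutive letters uncovered, and
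$|v|\leq k\ell+k+1$. The height of $v$ is at most $2|v|$. By
Lemma~\ref{intervals}, given $n$, there is $t$ such that all descending links above
height $t$ are $n$-connected. Then $\tY_S^{\leq t}$ is $n$-connected, and $G_S$ is
of type $F_{n+1}$.
\end{proof}

\subsection{From type $FP_2$ to type $F_\infty$}

\begin{thm}\label{main}
For a diagram group $G$, the following conditions are equivalent:
\begin{enumerate}
\item $G$ is of type $FP_2$ over some nonzero commutative ring;
\item $G$ is finitely presented;
\item $G$ is of type $F_\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ hold for all groups. Assume (1).
Then $G$ is finitely generated, so it is a diagram group of a finite complex by
Proposition~\ref{fg}. By Theorems~\ref{retract} and~\ref{GSfinite}, it is a retract
of a group of type $F_\infty$. This property passes to retracts \cite{Alo}.
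\end{proof}

Example~\ref{queue} shows that $FP_2$ cannot be weakened to finite generation. The
closed subgroups of $F$ in the sense of Golan and Sapir \cite{GoS} are diagram
groups. So, in contrast with the subgroups of \cite{BGK}:

\begin{cor}
A closed subgroup of $F$ which is of type $FP_2$ is of type $F_\infty$.
\end{cor}

\subsection{Finite classifying spaces and Thompson's group}

The next lemma is due to Guba and Sapir \cite{GS99}. We include a short proof.

\begin{lem}\label{idem}
Let $u$ be a nonempty word of $K$ with $[uu]=[u]$. If $[w]=[aub]$ for some possibly
empty words $a$ and $b$, then $D(K,w)$ contains $F$.
\end{lem}

\begin{proof}
Choose an edge path from $u$ to $uu$, and let $T$ be its transport.
Lemma~\ref{subst}, followed by concatenation with $a$ and $b$, gives a homomorphism
\[F\cong D(K_F,x^5)\longrightarrow D(K,au^5b)\cong D(K,w).\]
Every proper quotient of $F$ is abelian \cite{CFP}, so it suffices to find two
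conjugate elements with distinct images. Let $\lambda$ be the loop at $xx$ which
splits the first letter and then merges the last two letters. The transport along
its image sends $T^{-1}(|u|)$, which is less than $|u|$, to $|u|$. So this
transport is not the identity. The loops $x\lambda xx$ and $xx\lambda x$ are freely
homotopic, since $x$ and $xx$ are joined by an edge. The supports of the transports
along their images are distinct translates of one nonempty bounded set. Hence these
images are distinct.
\end{proof}

\begin{thm}\label{alt}
A finitely presented diagram group $G$ satisfies exactly one of the following
conditions:
\begin{enumerate}
\item $G$ contains $F$;
\item $G$ is a retract of the fundamental group of a finite nonpositively curved
cube complex.
\end{enumerate}
In the second case, $G$ has a finite classifying space, an at most quadratic Dehn
function and a solvable conjugacy problem.
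\end{thm}

\begin{proof}
The conditions exclude each other because $F$ has infinite cohomological dimension.
Write $G=D(K,w)$ with $K$ finite, and choose $S$ by Theorem~\ref{retract}. If $Y_S$
is finite, then (2) holds. Otherwise there are admissible words of arbitrarily
large length. Colour each pair of cuts of such a word by the class of the factor
between them, which is an element of $S$. By Ramsey's theorem, a long enough word
has three cuts whose three pairs have the same colour $s$. Then $ss=s$, and
Lemma~\ref{idem} gives (1).

Assume (2), and let $H$ be the fundamental group in question. It is a torsion-free
CAT(0) group. Its Dehn function is at most quadratic and its conjugacy problem is
solvable \cite{BH}, and both properties pass to retracts (see \cite{BMS} for the
first). The space $K(G,1)$ is dominated by a finite complex. Its finiteness
obstruction \cite{Wall} lies in $\widetilde{K}_0(\Z G)$, which is a retract of
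$\widetilde{K}_0(\Z H)$. The latter vanishes for torsion-free CAT(0) groups
\cite{BL}.
\end{proof}

\begin{cor}
A finitely presented diagram group which contains $\Z\wr\Z$, or more generally free
abelian groups of all finite ranks, contains $F$.
\end{cor}

\section{Dehn function}\label{s-dehn}

Fix a finite complex $K$, a word $w$ and a set $S$. Write $Y=Y_S$, take
$o=\sh{[w]}$ as base point of $G_S$, and choose a lift $\tilde o$ of $o$ to the
universal cover $\tY$. Fix a finite presentation of $G_S$, with word length $|g|$
and Dehn function $\delta$. Let $\|g\|$ be the least length of an edge loop at $o$
representing $g$. Since $Y$ is locally finite, the number
$f(t)=\max\{|g| : \|g\|\leq t\}$ is finite.

Loops of $\tY$ have quadratic area, but the action of $G_S$ need not be cocompact,
so the filling may pass through long words. We are going to replace each of its
edges by a loop at $o$ of logarithmic length.

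\subsection{Erasing the cuts in a random order}

Let $\tilde v$ be a vertex of $\tY$ over the word $v$. Transport from $\tilde v$ to
$\tilde o$ is a well-defined homeomorphism $[0,|v|]\to[0,1]$, by
Section~\ref{s-transport}. The image of a cut is called its \emph{date}. The cuts
of $\tilde v$ have distinct dates, and a move preserves the date of every cut which
is not strictly inside its block.

Let $\prec$ be any total order on the set $]0,1[$. It determines a descending path
$c(\tilde v)$ from $v$ to $o$ in $Y$. First replace the edges of $K$ by shortcuts,
from left to right. Then erase the interior cuts, in the $\prec$-increasing order
of their dates. For an oriented edge $\alpha$ of $\tY$ from $\tilde v$ to
$\tilde v'$, let $g(\alpha)\in G_S$ be the class of the loop
\[c(\tilde v)^{-1}\cdot\alpha\cdot c(\tilde v'),\]
where $\alpha$ is projected to $Y$. The product of the $g(\alpha)$ along a closed
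path of $\tY$ is $1$. Their product along a lift of a loop at $o$ is the class of
that loop.

The choice of $\prec$ in the next lemma is the idea behind the randomized search
trees of Seidel and Aragon \cite{SA}.

\begin{lem}\label{log}
There is a constant $C$ with the following property. Let $n\geq2$, and consider at
most $3n^2$ edges of $\tY$ lying within distance $n$ of $\tilde o$. Then there is
an order $\prec$ such that $\|g(\alpha)\|\leq C\log n$ for each of these edges.
\end{lem}

\begin{proof}
First fix $\prec$, and let $\alpha$ lie over a move from $v=ar^\epsilon b$ to
$v'=ar^{-\epsilon}b$. Read the interior cuts of $v$ leftwards, starting from the
left end of the block. Call a cut a \emph{record} if its date is $\prec$-greater
than all those read before it. Define records in the same way when reading
rightwards from the right end of the block. Let $k$ be the total number of records.
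They divide $a$ and $b$ into $k$ \emph{pieces} in all. The records and the pieces
are the same for $\tilde v$ and $\tilde v'$. We claim that
\begin{equation}\label{records}
\|g(\alpha)\|\leq 2(k+2\ell)+1.
\end{equation}

Call a move of $c(\tilde v)$ \emph{inner} if it replaces a letter of a piece by a
shortcut, or erases a cut strictly inside a piece. By the definition of records,
all inner moves of a piece take place before an end of this piece is erased.
Suppose that a move which is not inner is immediately followed by an inner move of
some piece. The ends of that piece are still present after the first move, so the
block of the first move is outside the piece. The two moves therefore span a square,
which belongs to $Y$ by Lemma~\ref{basic}(1), and they can be exchanged. After
finitely many exchanges we find that $c(\tilde v)$ is homotopic in $Y$ to
$d\cdot c_0$, where $d$ consists of the inner moves. The path $d$ ends at
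$a_0r^\epsilon b_0$, where $a_0$ and $b_0$ have one shortcut for each piece. The
path $c_0$ has length at most $k+2\ell$.

In the same way $c(\tilde v')$ is homotopic to $d'\cdot c_0'$, and $d'$ performs in
$a$ and $b$ the same sequence of moves as $d$. Each of these moves spans a square
with the cell $r$. Its top vertex descends from $v$ or from $v'$, so the square is
in $Y$. Hence $d^{-1}\cdot\alpha\cdot d'$ is homotopic to the single move from
$a_0r^\epsilon b_0$ to $a_0r^{-\epsilon}b_0$. This proves (\ref{records}).

Now order uniformly at random the finite set of dates of the interior cuts of the
extremities of the given edges. In a sequence of $j$ distinct dates, the events
``the $i$th term is a record'' are independent and have probability $1/i$. If $R$
is the number of records, the expectation of $2^R$ is thus
$\prod_{i=1}^j(1+1/i)=j+1$. We are concerned with at most $6n^2$ sequences. Each has
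at most $n\ell$ terms, since a move changes the length of a word by less than
$\ell$. So for some order the sum of the numbers $2^R$ is at most $6n^2(n\ell+1)$.
Extend this order to $]0,1[$. Then $k=O(\log n)$ uniformly for the given edges, and
(\ref{records}) concludes.
\end{proof}

\subsection{An almost quadratic bound}

\begin{lem}\label{rec}
Let $\varphi:[0,\infty[\to[0,\infty[$ be non-decreasing, and let $A,c,d>0$. Suppose
that $\varphi(n)\leq An^d\varphi(A(\log n)^c)$ for all large integers $n$. Then
$\varphi(n)=O(n^{d+\varepsilon})$ for every $\varepsilon>0$.
\end{lem}

\begin{proof}
Put $m=\lceil A(\log n)^c\rceil$. There is $n_0$ such that for $n\geq n_0$ the
hypothesis holds, $1\leq m<n$ and $Am^{d+\varepsilon}\leq n^\varepsilon$. Choose $B$
with $\varphi(n)\leq Bn^{d+\varepsilon}$ for $1\leq n<n_0$. The same inequality
follows for all $n$ by induction.
\end{proof}

\begin{thm}\label{dehn}
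The Dehn function of a finitely presented diagram group is
$O(n^2(\log n)^{2+\varepsilon})$ for every $\varepsilon>0$.
\end{thm}

\begin{proof}
The Dehn function of a retract is dominated by that of the ambient group
\cite{BMS}. By Proposition~\ref{fg} and Theorem~\ref{retract}, it is enough to
bound $\delta$.

Apply Lemma~\ref{log} to the lift at $\tilde o$ of a loop of length at most $n$. We
get $f(n)\leq nf(C\log n)$, so $f(n)=O(n^{1+\varepsilon})$ by Lemma~\ref{rec}.

Represent each generator of $G_S$ by a loop at $o$ with at most $C_0$ edges, where
$C_0\geq4$ is an integer. Let $W$ be a word of length at most $m$ in the generators
which represents $1$, and put $n=C_0m$. It gives a closed path $\gamma$ of $\tY$ at
$\tilde o$, of length at most $n$. We contract $\gamma$ in the median graph
$\tY^{(1)}$ as follows. Take a vertex $y$ of the path at maximal distance from
$\tilde o$. Its two neighbours on the path are closer to $\tilde o$. If they
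coincide, cancel the backtrack. If not, replace $y$ by the median of $\tilde o$ and
of these two neighbours, which pushes the path across a $4$-cycle. Each step lowers
the sum of the distances from $\tilde o$ to the vertices of the path. So there are
at most $n^2$ steps. They involve at most $n+2n^2\leq3n^2$ edges, all within
distance $n$ of $\tilde o$.

Choose $\prec$ for these edges by Lemma~\ref{log}, and put $L=f(C\log n)$. Represent
each $g(\alpha)$ by a word $W_\alpha$ of length at most $L$, with inverse words for
opposite orientations. Each letter of $W$ is equal in $G_S$ to the product of the
$W_\alpha$ along the corresponding part of $\gamma$. So $W$ is transformed into the
product of the $W_\alpha$ along $\gamma$ by at most $m$ relations of length at most
$1+C_0L$. Then each step of the contraction is a free cancellation, or the
application of a relation of length at most $4L$. Therefore
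\[\delta(m)\leq(m+C_0^2m^2)\,\delta(1+C_0L),\qquad L=O((\log m)^{1+\varepsilon}).\]
Lemma~\ref{rec} gives $\delta(m)=O(m^{2+\varepsilon})$. Substituting this bound in
the right-hand side gives
$\delta(m)=O(m^2(\log m)^{(1+\varepsilon)(2+\varepsilon)})$, and $\varepsilon$ is
arbitrary.
\end{proof}

\section{Why dimension two?}\label{s-why}

Let $H$ be any finitely presented group, and let $Z$ be a finite $2$-dimensional
CW-complex with fundamental group $H$. By \cite{GG}, $Glob(Z)$ is a finite
$3$-dimensional globular CW-complex, and its space of execution paths between its
two states is homotopy equivalent to $Z$. So in dimension $3$ every finitely
presented group is the fundamental group of a path space. Stallings' group
\cite{Sta}, which is not of type $F_3$, shows that Theorem~\ref{main} does not
extend. The Baumslag--Solitar group $BS(1,2)$, which is solvable and has exponential
Dehn function, does the same for Theorems~\ref{alt} and~\ref{dehn}.

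In dimension $2$, each globe contributes only an interval to the path space. All
cells of higher dimension come from globes placed one after the other in time.
Theorem~\ref{npc} uses this linear arrangement: a condition on the classes of
subpaths can involve at most two globes at once. The non-contracting condition is
needed as well. Two moves with empty blocks at the same cut could be placed in
either order, so they would span two different squares and the links would not be
simplicial.

\section{Concluding remarks and some open questions}

With respect to the properties $F_n$ and $FP_n$, there are exactly three kinds of
diagram groups: those which are not finitely generated, those which are finitely
generated and not of type $FP_2$ over any nonzero commutative ring, and those of
type $F_\infty$. A free group of infinite rank, $\Z\wr\Z$ and $F$ are respective
examples.

The exponent $2$ of $n$ in Theorem~\ref{dehn} is optimal, since $\Z^2$ is a diagram
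group. We have not been able to remove the logarithmic factor in general. It is
absent for $F$ \cite{Gu}, and for the groups which do not contain $F$
(Theorem~\ref{alt}).

\begin{question}
Is the Dehn function of every finitely presented diagram group at most quadratic?
\end{question}

Proposition~\ref{kernel} embeds the kernel $N_S$ in a right-angled Artin group, but
it does not do so for the diagram group itself.

\begin{question}
Does a finitely presented diagram group which does not contain $F$ embed in a
right-angled Artin group?
\end{question}

An arc of a circle also has two ends. This suggests replacing execution paths by
execution loops, which leads to the annular diagram groups of \cite{GS97}.

\begin{question}
Do Theorems~\ref{main} and~\ref{dehn} hold for annular diagram groups?
\end{question}

\end{document}
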